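\documentclass{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\qed{\hfill$\square$}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\A{{\mathbb A}}
\newcommand\PP{{\mathbb P}}
\newcommand\cO{{\mathcal O}}
\newcommand\cX{{\mathcal X}}
\newcommand\cY{{\mathcal Y}}
\newcommand\cE{{\mathcal E}}
\newcommand\cM{{\mathcal M}}
\newcommand\cond{{\mathfrak c}}
\newcommand\h{{\mathrm h}}
\newcommand\hF{{\mathrm{h_F}}}
\newcommand\hp{{\mathrm{h_p}}}
\newcommand\ha{{\mathrm{h_a}}}
\newcommand\hyp{{\bar\omega_{\mathrm{hyp}}}}
\DeclareMathOperator\dv{div}

\title{From Eisenstein to an Arithmetic Arakelov Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantitative Eisenstein theorem bounds the radii of convergence of an algebraic function by means of the height of its equation. We prove an inequality in the opposite direction for families of curves. In a non-isotrivial family of genus $g\ge2$, the Faltings height of every smooth fibre is bounded linearly by the heights of the base point and of the singular locus. Equations of the family do not enter, and nothing is assumed about its monodromy. The coefficient is $9g$, which is the best possible order in~$g$. We also give a completely explicit version and a bound for the heights of sections.
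\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Consider an algebraic function of one variable over a number field, and let~$B$ be a finite non-empty set containing its finite poles and branch points. Expand the function at a point $\tau\notin B$. Dwork, Robba, Schmidt and van der Poorten \cite{DR79,DP92,Sc90} showed that the $v$-adic radius of convergence is governed, up to a factor at small primes, by the distance $R_v=\min_{b\in B}|\tau-b|_v$. Thus the central quantity in the Eisenstein theorem is
\begin{equation}\label{eE}
E(\tau,B)=\sum_v\log R_v^{-1},
\end{equation}
the sum being weighted as in Section~\ref{snot}. Bilu and Borichev~\cite{BB11} estimate it, and then the coefficients of the expansion, through the height of an equation of the function.

In Diophantine constructions one often knows~$B$ but has no equation, and one would like to recover the height from~$B$ alone. For finite coverings of the line this is the quantitative Riemann existence theorem of Bilu and Strambi~\cite{BS10}; Javanpeykar~\cite{Ja14} later bounded the Faltings height of a covering polynomially in its degree. The next objects determined by~$B$ up to finitely many choices are the non-isotrivial families of curves of genus $g\ge 2$, by the theorem of Parshin and Arakelov \cite{Pa68,Ar71}. Their \emph{degree} is controlled by the Arakelov inequality: over the line, the Hodge bundle has degree at most $\frac g2(|B|-1)$. Their \emph{number} was bounded by Caporaso and Heier \cite{Ca02,He04}. We prove the corresponding inequality for their \emph{arithmetic height}, over a base of any dimension.

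Below $\hF$ is the stable Faltings height, and $\hp$, $\ha$ are the projective and the affine height.

\begin{theorem}[Arithmetic Arakelov inequality]\label{tmain}
Let $F\in\bar\Q[z_1,\ldots,z_r]$ be a non-zero polynomial of total degree~$m$, and let~$X$ be a non-isotrivial family of smooth projective curves of genus $g\ge2$ over the open set $F\ne0$ of $\A^r_{\bar\Q}$. For $a\in\bar\Q^r$ with $F(a)\ne0$ put
$$
\cond=\hp(F)+m\,\ha(a)+m\log(10r).
$$
Then
\begin{equation}\label{elin}
\hF(X_a)\le 9g\,\cond+c(g),
\end{equation}
where $c(g)$ depends only on~$g$. Also,
\begin{equation}\label{equad}
\hF(X_a)\le 2g(g-1)\bigl(\cond+8g\log 4g\bigr).
\end{equation}
\end{theorem}

For $r=1$ the height $\hp(F)$ is, up to $O(m)$, the sum of the heights of the points removed from the base. So~\eqref{elin} is an inequality between height and conductor, of the kind conjectured by Szpiro, for all non-isotrivial curves over $\bar\Q(z)$. The primes at which the whole family degenerates do not occur in it. The Jacobian of the family may have a constant part. This is special to curves: for abelian varieties the statement is false, since one can multiply by a constant factor of large height.

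The order in~$g$ in~\eqref{elin} is optimal. For even $n\ge4$ the curves $y^n=x(x-1)^{n-1}(x-z)$ have genus $g=n-1$ and are smooth for $z\neq0,1$, and their Hodge bundle has degree $n/4$, see~\cite{EKZ11}. Hence $\hF(X_a)/\cond\to(g+1)/8$ as $\ha(a)\to\infty$. We do not claim that the number~$9$ is optimal, and we have not computed $c(g)$. Our method needs a derivation of the base field, so it does not give Szpiro's conjecture over number fields.

The first step is the following converse of the Eisenstein estimate, where the base may be any curve. We call a covering \textsl{admissible} if it is a composition of finite \'etale Galois coverings of connected curves.

\begin{theorem}\label{tpoint}
Let $U\to\A^1\setminus B$ be an admissible covering of degree~$N$ over~$\bar\Q$, and $X\to U$ a non-isotrivial family of smooth projective curves of genus $g\ge2$. Let $u\in U(\bar\Q)$ lie above~$\tau$. Unless~$u$ is one of the finitely many zeros of the Kodaira--Spencer map,
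$$
\hF(X_u)\le 2g(g-1)\bigl(E(\tau,B)+2\log N+8g\log 4g\bigr).
$$
\end{theorem}

Several ideas are borrowed. Szpiro~\cite{Sz81} bounded the geometric invariants of a family by playing its Kodaira--Spencer class against a vanishing theorem. Soul\'e~\cite{So94} proved the arithmetic form of that vanishing theorem, and it is our main tool. We add three things to it. First, an Eisenstein theorem for families bounds the Kodaira--Spencer class at every place. Second, a suitable metric converts Soul\'e's inequality into a bound for~$\hF$ with no analytic invariants left over. Third, to pass from $g^2$ to~$g$, we confront an arithmetic version of the Kawamata--Viehweg theorem on the fibres with the Bogomolov--Sommese theorem on the total space.

\paragraph{Plan of the article}
Section~\ref{snot} fixes the notation, and Section~\ref{sest} contains auxiliary estimates. The local Eisenstein theorem is proved in Section~\ref{sloc}. In Section~\ref{stan} we study the heights of tangent vectors to the moduli space. Theorem~\ref{tpoint} and inequality~\eqref{equad} follow in Section~\ref{sexp}, and inequality~\eqref{elin} in Section~\ref{slin}. Section~\ref{ssec} treats sections.

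\section{Notation and Conventions}\label{snot}

All objects are defined over a number field~$K$, which is enlarged when needed. Absolute values extend the standard ones of~$\Q$. In every sum over places the term at~$v$ carries the weight $[K_v:\Q_v]/[K:\Q]$. Arithmetic degrees and intersection numbers are divided by $[K:\Q]$.

Let~$X$ be a smooth projective curve, $\cX$ a regular projective model over~$\cO_K$, and~$\bar L$ a line bundle on~$\cX$ of degree~$d$ on~$X$, with a smooth hermitian metric. We call~$\bar L$ \textsl{nef} if its curvature is non-negative and so is its degree on every curve in~$\cX$. For a non-zero section $\sigma\in H^0(X,L^j)$ put
$$
\h_\infty(\sigma)=\sum_v\log\sup_{X(\bar K_v)}\|\sigma\|_v,
$$
the norms at finite places coming from the model. If~$\bar L$ is nef, then intersecting it with the divisor of~$\sigma$ gives
\begin{equation}\label{enef}
j\,\bar L^2\ge-d\,\h_\infty(\sigma).
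\end{equation}
The Hodge index theorem of Faltings and Hriljac~\cite{Fa84} states that a hermitian line bundle of degree~$0$ on~$X$ has non-positive self-intersection.

Now let~$X$ have genus $g\ge2$, let~$\cX$ be its minimal regular model, assumed semistable, and let~$\omega$ be the relative dualizing sheaf. Then $\hF(X)$ is the arithmetic degree of $H^0(\cX,\omega)$ for the norm $\|\alpha\|_{L^2}^2=\frac i2\int\alpha\wedge\bar\alpha$. A conformal metric $\rho\,|dx|^2$ defines a metric on~$\omega$ by $\|dx\|^2=1/\rho$.

A \textsl{tangent vector} is a non-zero $\xi\in H^1(X,\omega^{-1})$. At a finite place, $\|\xi\|_v$ is the norm defined by the lattice $H^1(\cX,\omega^{-1})$, which is dual to $H^0(\cX,\omega^2)$. At an infinite place it is the Teichm\"uller norm, that is, the infimum of $\sup|\mu|$ over the smooth Beltrami differentials~$\mu$ representing~$\xi$. We put
$$
\h(\xi)=\sum_v\log\|\xi\|_v.
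$$

\section{Some Estimates}\label{sest}

\subsection{Local Estimates}

The first lemma plays the part of the Dwork--van der Poorten bound.

\begin{lemma}\label{lder}
Let $k'/k$ be a Galois extension of degree~$n$ of discretely valued fields of characteristic~$0$, and let~$k$ contain the $n$-th roots of unity. If a derivation~$\partial$ satisfies $|\partial x|\le c|x|$ on~$k$, then $|\partial x|\le c|n|^{-2}|x|$ on~$k'$.
\end{lemma}

\paragraph{Proof}
We may complete both fields. The inertia group is solvable, so it suffices to treat unramified extensions and cyclic extensions of prime degree.

An unramified extension has an orthonormal basis consisting of powers of an element~$y$ whose minimal polynomial~$P$ is integral and satisfies $|P'(y)|=1$. Differentiating $P(y)=0$ gives $|\partial y|\le c$. Hence the constant~$c$ is unchanged.

In a cyclic extension of prime degree~$\ell$, write~$x$ as a sum of eigenvectors~$x_i$ of the Galois group. Then $|x_i|\le|\ell|^{-1}|x|$. Since $x_i^\ell\in k$, we have $|\partial x_i|\le c|\ell|^{-1}|x_i|$.\qed

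\medskip
We also recall the standard negativity lemma.

\begin{lemma}\label{lneg}
Consider a regular surface with connected projective fibres over a curve or a discrete valuation ring. Let $\Gamma_1,\ldots,\Gamma_k$ be vertical integral curves whose union contains no fibre. Let~$W$ be a $\Q$-divisor with $W\cdot\Gamma_i\le0$ for all~$i$. Assume that every other curve meeting some~$\Gamma_i$ has a non-negative coefficient in~$W$. Then so do the~$\Gamma_i$.
\end{lemma}

\paragraph{Proof}
Let $-W_-$ be the part of~$W$ formed by the~$\Gamma_i$ with negative coefficients. Then $0\ge W\cdot W_-\ge-W_-^2$. The intersection form on the~$\Gamma_i$ is negative definite, so $W_-=0$.\qed

\subsection{Global Estimates}

Let~$\bar L$ be nef of degree $d>0$ on a regular model~$\cX$, and let $\xi\in H^1(X,L^{-1})$ be non-zero. At finite places let $\|\xi\|_v$ be the norm defined by the image of $H^1(\cX,L^{-1})$. At infinite places let $\|\xi\|_{2,v}$ be the minimum of $\|\beta\|_2$ over the Dolbeault representatives~$\beta$ of~$\xi$. Here, for $\beta=b\,d\bar x$,
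$$
\|\beta\|_2^2=\frac i{2\pi}\int\|b\|^2\,dx\wedge d\bar x.
$$
Put
$$
\h_2(\xi)=\sum_{v\nmid\infty}\log\|\xi\|_v+\sum_{v\mid\infty}\log\|\xi\|_{2,v}.
$$
The class~$\xi$ defines an extension of~$L$ by~$\cO_X$. If it is semistable, put $\nu=d/2$. Otherwise its destabilizing line subbundle maps isomorphically onto $L(-Z)$ for an effective divisor~$Z$, and we put $\nu=\deg Z$. In this case $1\le\nu<d/2$, and~$\xi$ vanishes in $H^1(X,L^{-1}(Z))$.

The next proposition is due to Soul\'e~\cite{So94}; see also \cite[Section~3.7]{So04}. We repeat his argument in our normalization.

\begin{proposition}[Soul\'e]\label{psoule}
We have
$$
0\le\frac{\nu}{d^2}\,\bar L^2\le\h_2(\xi)+\frac12-\frac12\log\nu.
$$
\end{proposition}

\paragraph{Proof}
We use two facts about a hermitian bundle~$\bar\cE$ of rank~$2$ on~$\cX$, see \cite{Mo94,So94}. If its generic fibre is semistable, then $\hat c_1^2\le4\hat c_2$ (Miyaoka, Moriwaki, Soul\'e). If~$\bar M$ is a line subbundle with quotient~$\bar Q$, both with the induced metrics, and~$\beta_v$ is its second fundamental form, then
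\begin{equation}\label{ebc}
\hat c_2(\bar\cE)=\bar M\cdot\bar Q+\frac12\sum_{v\mid\infty}\|\beta_v\|_2^2.
\end{equation}

Let~$\bar I$ be the metrized fractional ideal in which~$1$ has norm $1/\|\xi\|_v$ at finite places and $\sqrt\nu/\|\xi\|_{2,v}$ at infinite places. Its degree is $s=\h_2(\xi)-\frac12\log\nu$. The class~$\xi$ comes from an extension $0\to I\to\cE\to L\to0$ on~$\cX$. The minimal representatives of~$\xi$ give smooth splittings, which we declare orthogonal. Then
$$
\hat c_1^2=\bar L^2+2ds,\qquad \hat c_2=ds+\nu/2.
$$
In the semistable case we obtain $\bar L^2\le2d(s+1/2)$, as required.

In the unstable case, blow up~$\cX$ until the destabilizing subbundle extends to a subbundle~$\bar M$. Put $\bar Z=\bar L-\bar M$. The map $M\to L$ is an integral section of~$\bar Z$ of norm at most~$1$, so $\bar L\cdot\bar Z\ge0$. The quotient of~$\bar\cE$ by~$\bar M$ is $\bar I+\bar Z$, and~\eqref{ebc} gives
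$$
\bar L\cdot\bar Z-\bar Z^2\le\nu(s+1/2).
$$
The Hodge index theorem gives $(d\bar Z-\nu\bar L)^2\le0$. Hence the left-hand side is at least
$(1-2\nu/d)\,\bar L\cdot\bar Z+(\nu/d)^2\bar L^2\ge(\nu/d)^2\bar L^2$.\qed

\medskip
In the rest of this section~$\cX$ is the minimal semistable model of a curve of genus $g\ge2$, and $d=2g-2$. Let~$\rho_0$ be the metric which lifts to $16(1-|\zeta|^2)^{-2}|d\zeta|^2$ on the unit disc. Its area is $16\pi(g-1)$. Let~$\hyp$ be~$\omega$ with this metric at every infinite place, and let $\h_\omega$ be the associated height on $X(\bar\Q)$.

\begin{lemma}\label{lhyp}
The bundle $\hyp$ is nef.
\end{lemma}

\paragraph{Proof}
Its curvature and its vertical degrees are non-negative, so we must prove that $\h_\omega(x)\ge0$ for $x\in X(K)$. We use the direct image of a Green function of a disc, as Bost and Charles do in~\cite{BC22}.

Fix a smooth rotation-invariant probability measure~$\mu_0$ supported in $1/2\le|w|\le3/5$, and put $k(\zeta)=\int\log^+|w/\zeta|\,d\mu_0(w)$. At each infinite place let~$\varphi$ be a universal covering by the unit disc with $\varphi(0)=x$, and put
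$$
\gamma(y)=\sum_{\varphi(\zeta)=y}k(\zeta).
$$
Let~$\bar x$ be $\cO(x)$ with the metric $\|1\|=\exp(-\gamma)$. Its curvature is $\varphi_*\mu_0\ge0$. By Jensen's formula,
$$
\int\gamma\,c_1(\hyp)=-\int\log(1-|w|^2)\,d\mu_0(w)\le\log2.
$$
Therefore $\hyp\cdot\bar x\le\h_\omega(x)+\log2$.

Adjunction identifies $\cO(x)|_x$ with $\omega^{-1}|_x$. The vector $\partial/\partial\zeta$ has norm at most~$2$ in the first bundle, because $\gamma\circ\varphi\ge k$, and norm~$4$ in the second. Since $\gamma\ge0$, we get $\bar x^2\ge-\h_\omega(x)+\log2$. As $d\ge2$, the Hodge index theorem yields
$$
0\ge(\hyp-d\bar x)^2\ge\hyp^2-d(d+2)\h_\omega(x).
$$
Thus $\inf\h_\omega$ is finite and $\hyp^2\le d(d+2)\inf\h_\omega$. On the other hand, $2d\inf\h_\omega\le\hyp^2$ by Zhang \cite[Theorem~6.3]{Zh92}. Hence $\inf\h_\omega\ge0$.\qed

\medskip
Finally, the absolute Siegel lemma (\cite[Theorem~5.2]{Zh95}, \cite[Lemme~4.7]{DP99}) gives a non-zero differential $\alpha\in H^0(X,\omega)\otimes\bar\Q$ such that
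\begin{equation}\label{esiegel}
\sum_v\log\|\alpha\|_v\le-\frac{\hF(X)}g+\frac12\log g.
\end{equation}
Here we use the lattice norms at finite places and the $L^2$-norms at infinite places.

\section{Local Eisenstein Theorem for Families}\label{sloc}

We keep the set-up of Theorem~\ref{tpoint}, with $B\subset K$, and write~$t$ for the coordinate on~$\A^1$. Let $\xi_u\in H^1(X_u,\omega^{-1})$ be the Kodaira--Spencer class of $\partial/\partial t$. It may be regarded as the first Taylor coefficient of the family at~$u$.

\begin{theorem}[Local Eisenstein Theorem]\label{tloc}
Put $T=\bigl((4g)!\,N\bigr)^2$. Then
$$
\|\xi_u\|_v\le
\begin{cases}
R_v^{-1},&v\mid\infty,\\
|T|_v^{-1}R_v^{-1},&v\nmid\infty.
\end{cases}
$$
\end{theorem}

\paragraph{Proof}
Let~$v$ be infinite. The disc $|t-\tau|<R_v$ lifts to~$U$ and maps holomorphically to Teichm\"uller space. By Royden~\cite{Ro71}, the Teichm\"uller metric is the Kobayashi metric. This gives the assertion.

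Now let $v\mid p$. Choose $b\in B$ nearest to~$\tau$ and put $z=(t-\tau)/(b-\tau)$. Then~$B$ avoids the disc $|z|<1$. We must show that the Kodaira--Spencer class of $\partial=T\,\partial/\partial z$ is integral at~$u$. We prove integrality on the boundary of the disc, and then apply a maximum principle.

\textsl{Step 1: a model.} If $p=2$, take $\ell=3$. Then $\mathrm{ord}_2|\mathrm{Sp}_{2g}(\Z/\ell)|=3g+\mathrm{ord}_2\,g!=\mathrm{ord}_2(4g)!$. If~$p$ is odd, take a prime $\ell\ge3$ which is a primitive root modulo~$p^2$. Then $\mathrm{ord}_p|\mathrm{GL}_{2g}(\Z/\ell)|=\mathrm{ord}_p(pk)!$, where $k=\lfloor2g/(p-1)\rfloor$, and $pk\le3g$. In both cases the family acquires a level~$\ell$ structure on a Galois \'etale covering of~$U$ whose degree has $p$-part dividing $(4g)!$. Let~$Y$ be the smooth compactification of this covering.

The moduli scheme of level~$\ell$ has a projective compactification over $\Z[1/\ell]$ which carries a stable curve \cite[2.24]{dJ96}. Hence~$Y$ has a regular projective model~$\cY$ over~$\cO_v$ on which~$z$ defines a morphism to $\PP^1_{\cO_v}$ and the family extends to a stable curve $f:\cX\to\cY$. Pairing with the Kodaira--Spencer class of~$\partial$ is a non-zero linear map from $f_*\omega^2$ to the function field of~$\cY$. After further blowing up, its image is $\cO(-W)$ for a divisor~$W$.

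\textsl{Step 2: the boundary.} Let~$R$ be the local ring of a vertical component dominating the special fibre of~$\PP^1$. Its absolute value extends the Gauss norm, for which $|dx/dz|\le|x|$. By Lemma~\ref{lder}, we have $|\partial x|\le|x|$ on the fraction field of~$R$.

\'Etale locally, $\cX_R$ is given by $R[x]$ or by $R[x,y]/(xy-c)$ with $c\ne0$. The derivation~$\partial$ lifts to these rings by $\partial x=0$ and $\partial y=(\partial c/c)y$. The difference of two lifts is a section of~$\omega^{-1}$ outside the nodes, hence everywhere, because $\cX_R$ is normal. So the Kodaira--Spencer class lies in $H^1(\cX_R,\omega^{-1})$. Our component therefore has a non-negative coefficient in~$W$.

\textsl{Step 3: the interior.} Let~$o$ be the point $z=0$ of the special fibre of~$\PP^1$, and let the~$\Gamma_i$ be the curves of~$\cY$ contracted to~$o$. A horizontal curve meeting the fibre over~$o$ comes from a point with $|z|<1$. There the family is smooth and~$z$ is \'etale, so the coefficient of this curve in~$W$ is non-negative.

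By Koll\'ar \cite[Theorem~4.3]{Ko90}, the bundle $f_*\omega^2$ is nef for every family of stable curves over a complete curve, in any characteristic. Since $\cO(-W)$ is a quotient of this bundle, $W\cdot\Gamma_i\le0$. By Lemma~\ref{lneg}, $W$ is effective near the fibre over~$o$.

Restrict to the section of~$\cY$ defined by a point above~$u$. We find that the class of~$\partial$ pairs integrally with $H^0(\cX_u,\omega^2)$.\qed

\medskip
Sum over~$v$ and use $\log n!\le n\log n-n+\log n+1$. For $\xi_u\ne0$ we obtain
\begin{equation}\label{eglob}
\h(\xi_u)+\log g+2\le E(\tau,B)+2\log N+8g\log4g.
\end{equation}

\section{Heights of Tangent Vectors}\label{stan}

A curve of large height has no tangent vector of small height.

\begin{theorem}\label{ttan}
Every tangent vector~$\xi$ at a curve~$X$ of genus $g\ge2$ satisfies
$$
\hF(X)\le2g(g-1)\bigl(\h(\xi)+\log g+2\bigr),\qquad
\hyp^2\le(2g-2)^2\bigl(\h(\xi)+\log g+2\bigr).
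$$
\end{theorem}

\paragraph{Proof}
At each infinite place take an orthonormal basis $\alpha_1,\ldots,\alpha_g$ of the holomorphic differentials, and put $\rho=\rho_0+\sum|\alpha_i|^2$. Let~$\bar L$ be~$\omega$ with this metric, and $d=2g-2$. Locally $\log\rho$ is subharmonic, and $\rho\ge\rho_0$. So~$\bar L$ is nef by Lemma~\ref{lhyp}.

The area of~$\rho$ is $16\pi(g-1)+g\le17\pi g$. Hence $\|\xi\|_{2,v}^2\le17g\|\xi\|_v^2$. Since $\nu\ge1$, Proposition~\ref{psoule} gives
$$
\bar L^2\le d^2\bigl(\h(\xi)+\tfrac12\log g+2\bigr).
$$
The same argument applies to~$\hyp$ and proves the second inequality.

By the choice of~$\rho$, the supremum norm of a holomorphic differential is at most its $L^2$-norm. Thus~\eqref{enef} and~\eqref{esiegel} give $\hF(X)\le(g/d)\bar L^2+(g/2)\log g$. The first inequality follows.\qed

\medskip
The factor $g^2$ comes from the classes with small~$\nu$. To deal with them we show that a class of small height is concentrated at the multiple zeros of every small section. The proof uses the covering trick of Kawamata and Viehweg. It is essential that the degree of the covering disappears from the result.

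\begin{proposition}\label{pkv}
Let~$\bar L$ be nef of degree $d\ge2$, and let $\xi\in H^1(X,L^{-1})$ and $\sigma\in H^0(X,L^j)$ be non-zero. Assume that
$$
\h_\infty(\sigma)\le-j\bigl(2\h_2(\xi)+6\bigr).
$$
Put $D=j^{-1}\dv\sigma$. Then~$\xi$ vanishes in $H^1\bigl(X,L^{-1}(\lfloor D/1.98\rfloor)\bigr)$.
\end{proposition}

\paragraph{Proof}
Write~$L$ as a difference of very ample bundles on~$\cX$, and pull back the coordinatewise squaring maps of the two projective spaces. This gives a covering on which~$L$ is a square. Extract a root of~$\sigma$, take a Galois closure and resolve the singularities. We obtain a Galois covering $\pi:X'\to X$ of some degree~$n$, a nef bundle~$\bar P$ on a regular model of~$X'$ with $\bar P^{\otimes2}=\pi^*\bar L$, and a section $\eta\in H^0(X',P)$ with $\eta^{2j}=\pi^*\sigma$.

Let $\xi'=\eta\,\pi^*\xi\in H^1(X',P^{-1})$. Under the isomorphism $P^{-1}\simeq(\pi^*L^{-1})(\dv\eta)$, this is the image of $\pi^*\xi$, so it is Galois invariant. If $\xi'=0$, put $Z'=0$. Otherwise
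$$
\h_2(\xi')\le\h_2(\xi)+\tfrac12\log n+\h_\infty(\eta)\le\tfrac12\log n-3.
$$
Proposition~\ref{psoule} shows that the number~$\nu$ attached to~$\xi'$ satisfies $\nu\le n\exp(-5)<n/100$. In the semistable case we would have $\nu=nd/4$. So the extension is unstable, and~$\xi'$ vanishes in $H^1(X',P^{-1}(Z'))$ for an effective divisor~$Z'$ of degree~$\nu$.

The destabilizing subbundle is unique, so~$Z'$ is Galois invariant. Hence $Z'=\pi^*Z$ for an effective $\Q$-divisor~$Z$ of degree less than $1/100$. Taking invariants, we see that~$\xi$ vanishes in $H^1\bigl(X,L^{-1}(\lfloor D/2+Z\rfloor)\bigr)$.

Finally, suppose that $\lfloor D/2+Z\rfloor$ has coefficient $k\ge1$ at a point. Then $D/2$ has coefficient at least $k-0.01\ge0.99k$ there. So $\lfloor D/2+Z\rfloor\le\lfloor D/1.98\rfloor$.\qed

\section{Global Bounds: the Explicit Version}\label{sexp}

\paragraph{Proof of Theorem~\ref{tpoint}}
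Combine Theorem~\ref{ttan} with~\eqref{eglob}.\qed

\medskip
We pass to Theorem~\ref{tmain}, and first restrict the family to a line through~$a$. The directions in which it is isotrivial lie in a proper closed set. Hence there is a vector~$w$ of roots of unity along which it is not isotrivial. Parametrize this line by $a+t\varrho w$, where $\varrho=2^{1/k}$ with $k\ge2$, and write $X_t$ for the fibres.

Let~$B$ be the set of roots of $F(a+t\varrho w)$. It is non-empty, since otherwise Royden's theorem would make the Kodaira--Spencer map vanish. We choose~$k$ so that no conjugate of a point of~$B$ lies on the unit circle.

Let~$\zeta$ be a root of unity and put $G(t)=F\bigl(a+(\zeta+t)\varrho w\bigr)$. The coefficients of the $i$-th linear form $a_i+(\zeta+t)\varrho w_i$ have absolute values summing to at most $4\max\{1,|a_i|_v\}$ at infinite places. Therefore
$$
\hp(G)\le\hp(F)+m\,\ha(a)+m\log(4r+1).
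$$
The lower bound for the roots of a polynomial \cite[Proposition~3.2]{BB11} and the product formula give $E(\zeta,B)\le\hp(G)+\log2\le\cond$. So, for all but finitely many roots of unity~$\zeta$,
\begin{equation}\label{ezeta}
\h(\xi_\zeta)\le\cond+8g\log4g,\qquad \hF(X_\zeta)\le2g(g-1)(\cond+8g\log4g).
\end{equation}
Inequality~\eqref{equad} now follows from the next lemma.

\begin{lemma}
Let $\zeta_q$ be a root of unity of prime order~$q$. Then $\hF(X_0)\le\lim_{q\to\infty}\hF(X_{\zeta_q})$.
\end{lemma}

\paragraph{Proof}
Let~$\lambda$ be the determinant of the Hodge bundle on the moduli stack of principally polarized abelian varieties. A power~$\lambda^j$ is generated over~$\Z$ by finitely many modular forms~$\Theta_i$. The Hodge metric has logarithmic singularities relative to the metric defined by these forms \cite[Chapter~V]{FC90}.

Choose a generator~$\eta$ of~$\lambda^j$ on $\A^1_K\setminus B$ such that $\Theta_i=P_i\eta$ with coprime polynomials $P_i\in K[t]$. Put $\phi_v=-\log\|\eta\|_v$, so that $j\,\hF(X_t)=\sum_v\phi_v(t)$.

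At a finite place $\phi_v(t)=\log\max_i|P_i(t)|_v$. For large~$q$, its value at~$\zeta_q$ is the logarithm of the largest Gauss norm of the~$P_i$, for all finite~$v$ at once. Indeed, for almost all~$v$ both numbers are~$0$ by a B\'ezout identity. For the remaining~$v$, the degree of the reduction of~$\zeta_q$ tends to infinity. Thus $\phi_v(0)\le\phi_v(\zeta_q)$.

At an infinite place~$\phi_v$ is subharmonic outside~$B$, since $-\log\det\mathrm{Im}$ is plurisubharmonic on the Siegel space. Near $b\in B$ it is $O(\log\log|t-b|^{-1})$, so it extends subharmonically. Hence $\phi_v(0)$ is at most the mean of~$\phi_v$ on the unit circle. As~$\phi_v$ is continuous there, this mean is the limit of the averages over the conjugates of~$\zeta_q$.\qed

\section{Global Bounds: the Linear Version}\label{slin}

We keep the line of Section~\ref{sexp} and prove~\eqref{elin}. Put $d=2g-2$. All implied constants depend only on~$g$.

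\subsection{A Metric on the Universal Curve}

Fix an integral scheme~$\cM$, projective and flat over~$\Z$, with a finite surjective morphism to the moduli stack of stable curves of genus~$g$, see~\cite{Ko90}. Let $f:\mathcal C\to\cM$ be the stable curve and~$\Delta$ the boundary divisor. Fix a very ample bundle~$\Lambda$ on~$\cM$ with a Fubini--Study metric, and let $\h_\Lambda\ge0$ be its height.

The class $\kappa=f_*(c_1(\omega)^2)=12\lambda-\Delta$ is ample on~$\cM_\Q$, see~\cite{Mu77}. Outside~$\Delta$ the height attached to~$\Delta$ is bounded below. So Faltings' comparison of heights~\cite{Fa83} gives $\h_\Lambda\ll\max\{1,\hF\}$ there. Together with~\eqref{ezeta}, this yields an integer $C_0=C_0(g)$ such that
\begin{itemize}
\item $\deg\Lambda\le C_0\deg\kappa$ on every curve in~$\cM_{\bar\Q}$;
\item $\h_\Lambda\le C_0\cond$ at every point representing a curve~$X_\zeta$ from~\eqref{ezeta}.
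\end{itemize}
Put $\varepsilon=1/(200dC_0)$.

The bundle~$\omega$ on~$\mathcal C$ is relatively ample, and it is nef in every characteristic \cite[Theorem~0.4]{Ke99}. Hence the $\Q$-line bundle $A=\omega+\varepsilon f^*\Lambda$ is ample. A projective embedding over~$\Z$ by a multiple of~$A$ gives it a Fubini--Study metric, for which~$\bar A$ is nef.

For an algebraic point~$u$ outside~$\Delta$, let $\bar L_u$ be the bundle~$\omega$ on~$\cX_u$ with the metric of $\bar A-\varepsilon f^*\bar\Lambda$ multiplied by $\exp(-\varepsilon\h_\Lambda(u))$. It differs from the restriction of~$\bar A$ by a class of degree~$0$ on $\mathrm{Spec}\,\cO_K$. So the two bundles give the same intersection numbers and the same values of~$\h_\infty$. In particular, $\bar L_u$ is nef.

\begin{lemma}\label{luniv}
We have $\bar L_u^2\ge d\bigl(\hF(X_u)/g-O(1)\bigr)$. With respect to~$\bar L_u$, every tangent vector satisfies
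$$
\h_2(\xi)\le\h(\xi)+\varepsilon\h_\Lambda(u)+\tfrac12\log\bigl(2+\h_\Lambda(u)\bigr)+O(1).
$$
\end{lemma}

\paragraph{Proof}
The $L^2$-norm is positive and lower semicontinuous on the unit sphere bundle of $f_*\omega$ over the compact space $\cM(\mathbb C)$. Hence $\sup\|\alpha\|\ll\|\alpha\|_{L^2}$ for holomorphic differentials. The first assertion follows from~\eqref{enef} and~\eqref{esiegel}.

Near a node $xy=c$, the area form of a continuous metric on~$\omega$ is $O(|dx/x|^2)$. So, before rescaling, the area of a smooth fibre is $O(1+\gamma_\Delta)$, where $\gamma_\Delta\ge0$ is a Green function of~$\Delta$. The average of~$\gamma_\Delta(u)$ over the infinite places is $O(1+\h_\Lambda(u))$. The second assertion follows from $\|\xi\|_{2,v}^2\le\|\xi\|_v^2\cdot\mathrm{area}/\pi$ and the concavity of the logarithm.\qed

\medskip
Let $x=\hF(X_0)/g-O(1)$ be the lower bound for $\bar L_u^2/d$ that the lemma gives at points representing~$X_0$. We may assume that $x>0$. At points representing~$X_\zeta$, the lemma and~\eqref{ezeta} give
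\begin{equation}\label{eh2}
\h_2(\xi_\zeta)\le1.03\,\cond+C_1,\qquad C_1=C_1(g).
\end{equation}

\subsection{An Auxiliary Section}

Choose a smooth projective curve~$C$ with a map $t:C\to\PP^1$, of degree~$n$ say, on which our family comes from a morphism $C\to\cM$. Let $f:S\to C$ be the minimal resolution of the stable family. Put $L=\omega_{S/C}$ and $b=L^2$. Then $b=\deg_C\kappa>0$, because the family is not isotrivial. Take a normal projective model of~$S$ over~$\cO_K$ to which the maps to~$\mathcal C$ and~$\PP^1$ extend.

Put $c=0.45\,b/d$. Let $\bar H$ be the pull-back of the Fubini--Study bundle under $t^k$, divided by~$kn$. It is nef and numerically equal to one fibre on~$S$. We take~$k$ so large that $c\bar H$ has height at most~$1$ above the roots of unity.

The section of $kn\bar H$ vanishing above $t=0$ is integral and has norm at most~$1$. Since~$\bar A$ is nef, this gives $\bar A^2\cdot\bar H\ge dx$. We thus have the arithmetic and the geometric estimate
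$$
(\bar A+c\bar H)^3\ge3c\,\bar A^2\cdot\bar H\ge1.35\,bx,\qquad
(A+cH)^2=b+2d\theta\le1.91\,b,
$$
where $\theta=c+\varepsilon\deg_C\Lambda$.

Yuan's theorem \cite[Theorem~2.2]{Yu08} states that, if $\bar A_1,\bar A_2$ are nef on an arithmetic threefold and $\bar A_1^3>3\bar A_1^2\cdot\bar A_2$, then a multiple of $\bar A_1-\bar A_2$ has a non-zero integral section of norm at most~$1$. Take $\bar A_1=\bar A+c\bar H$, and for~$\bar A_2$ the trivial bundle with the constant metric of degree $0.23\,x$. The hypothesis holds because $3\cdot0.23\cdot1.91<1.35$.

We obtain a non-zero section~$\sigma$ of some $j(A+cH)$. For all but finitely many points $u\in C$ above roots of unity, it restricts to a non-zero section~$\sigma_u$ of $\bar L_u^{\otimes j}$ with
\begin{equation}\label{esmall}
\h_\infty(\sigma_u)\le-j(0.23\,x-1).
\end{equation}
The effective $\Q$-divisor $D=j^{-1}\dv\sigma$ on~$S$ is numerically equivalent to $L+\theta H$, and $2d\theta\le0.91\,b$.

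\subsection{End of the Proof}

We claim that
\begin{equation}\label{eclaim}
0.23\,x-1<2(1.03\,\cond+C_1)+6.
\end{equation}
This gives $x\le9\,\cond+O(1)$, which is~\eqref{elin}.

Assume that~\eqref{eclaim} is false, and put $D_0=\lfloor D/1.98\rfloor$. Rounding down commutes with restriction to all but finitely many fibres. By~\eqref{eh2}, \eqref{esmall} and Proposition~\ref{pkv}, the Kodaira--Spencer class vanishes in $H^1(X_u,L^{-1}(D_0))$ for infinitely many~$u$. Over a dense open subset of~$C$ these classes form a section of a vector bundle. Hence the class vanishes on the generic fibre too.

Let $\Sigma\subset C$ be the set of points with singular fibre. The Kodaira--Spencer class is the class of the extension
$$
0\to f^*\Omega^1_C(\log\Sigma)\to\cE\to L\to0,\qquad \cE=\Omega^1_S(\log f^{-1}\Sigma).
$$
So on the generic fibre $L(-D_0)$ lifts to~$\cE$. Let $M\subset\cE$ be the saturated invertible subsheaf generically spanned by this lift. Then $M\simeq L(-Z)$, where~$Z$ is an effective divisor whose horizontal part is at most~$D_0$. In particular, $M$ has positive degree on the fibres.

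Let~$\Gamma$ be a vertical component of~$Z$. The map $M|_\Gamma\to\cE|_\Gamma$ is non-zero, and it lands in the trivial bundle $f^*\Omega^1_C(\log\Sigma)|_\Gamma$. Hence $M\cdot\Gamma\le0$. It follows that the union of these components contains no fibre. Moreover, $W=D/1.98-Z$ satisfies
$$
W\cdot\Gamma=\Bigl(\frac1{1.98}-1\Bigr)L\cdot\Gamma+M\cdot\Gamma\le0.
$$
All other curves have non-negative coefficients in~$W$. By Lemma~\ref{lneg}, $W$ is effective.

Numerically,
$$
M\equiv\frac{0.98\,L-\theta H}{1.98}+W.
$$
The class $0.98\,L-\theta H$ has positive degree on the fibres, and its square is $0.98(0.98\,b-2d\theta)>0$. So it is big, and therefore~$M$ is big. But the Bogomolov--Sommese theorem \cite[Corollary~6.9]{EV92} says that an invertible sheaf of logarithmic $1$-forms has Iitaka dimension at most~$1$. This contradiction proves~\eqref{eclaim} and completes the proof of Theorem~\ref{tmain}.\qed

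\section{Heights of Sections}\label{ssec}

Effective versions of Mordell's conjecture over function fields bound the degree of a section. Parshin's covering construction lets us bound its arithmetic height as well. We use the height~$\h_\omega$ of Lemma~\ref{lhyp}.

\begin{theorem}
Let $U\to\A^1\setminus B$ be an admissible covering of degree~$N$ over~$\bar\Q$. Let $X\to U$ be a family of smooth projective curves of genus $g\ge2$ with a section~$x$, and assume that the pointed family is not isotrivial. Then, for all but finitely many $u\in U(\bar\Q)$,
$$
\h_\omega\bigl(x(u)\bigr)\le32g^2\bigl(E(\tau,B)+2\log N+84g^2\bigr),
$$
where~$\tau$ is the image of~$u$.
\end{theorem}

\paragraph{Proof}
A Galois \'etale base change of degree at most $2^{4g^2}$ trivializes the $2$-torsion of the Jacobian. A non-zero $2$-torsion point, rigidified along~$x$, gives an \'etale double covering $X_1\to X$ in which~$x$ splits into sections $x_1,x_2$.

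The square roots of $\cO(x_1+x_2)$ in the relative Picard scheme form a torsor under $(\Z/2)^{4g-2}$. So one of them is defined after a further Galois \'etale base change of degree at most $2^{16g^2}$. The Picard group of the affine base curve is divisible, so we get a square root as a line bundle. It defines a double covering $X'\to X_1$ branched exactly along $x_1+x_2$.

The family~$X'$ is smooth of genus $g'=4g-2$. It is not isotrivial, by the theorem of de Franchis and Severi. Its base is admissible of degree~$N'$, with $2\log N'\le2\log N+28g^2$. Also $8g'\log4g'\le56g^2$.

Let $\pi:X'_{u'}\to X_u$ be the map on fibres. Write $\bar\omega'$ and~$\bar\omega$ for their bundles~$\hyp$. By Theorem~\ref{ttan} and~\eqref{eglob}, for all but finitely many~$u$,
$$
(\bar\omega')^2\le64g^2\bigl(E(\tau,B)+2\log N+84g^2\bigr).
$$

The map~$\pi$ extends to the stable models \cite[Proposition~4.4]{LL99}. Pull-back of differentials is an integral section of $\bar R=\bar\omega'-\pi^*\bar\omega$. Indeed, $\omega$ is \'etale locally generated by some $dy$ or $dy/y$, and such forms are regular at the generic points of a reduced special fibre. This section has norm at most~$1$ by the Schwarz lemma, and it vanishes at two points above $x(u)$. Since $\bar\omega'$ and $\pi^*\bar\omega$ are nef,
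$$
(\bar\omega')^2\ge\bar\omega'\cdot\pi^*\bar\omega=(\pi^*\bar\omega)^2+\bar R\cdot\pi^*\bar\omega\ge2\,\h_\omega\bigl(x(u)\bigr).\eqno\square
$$

\end{document}
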